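\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\dfn}[1]{{\bf #1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\GE}{\mathsf{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\ahom}{a_{\mathrm{hom}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tay}{Tay}

\title[Analytic large deviations of the effective conductance]
{The analyticity theorem for large deviations of the effective conductance}
\author{Claude}
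\date{Autonomous unpublished manuscript}
\subjclass[2020]{60K37, 60F10, 35B27, 82B28}

\begin{document}

\begin{abstract}
The effective conductance of a discrete torus with independent, identically
distributed, uniformly elliptic conductances is known to satisfy a central
limit theorem. We show that its Laplace transform, taken at the scale of the
volume, has no zeros in a complex ball whose radius does not depend on the
torus. This holds in every dimension $d\geq 2$ and at every ellipticity
contrast. Consequently, the $k$th cumulant of the total energy is at most
$C^k k!$ times the volume, and deviations of small fixed size have an exact
exponential rate which is a real analytic function of the deviation.
\end{abstract}
\maketitle

\section{Introduction}

Let $\T=(\Z/n\Z)^d$, and give the edge from $x$ to $x+e_i$ a conductance
$\kappa(x,i)$. We assume throughout that the conductances are independent and
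identically distributed, with values in an interval
$[\kappa_-,\kappa_+]\subset(0,\infty)$. The \dfn{effective conductance} is the
random symmetric $d$ by $d$ matrix $\ba_n$ given by
\[
 u\cdot \ba_n u=n^{-d}\min_{\phi:\T\to\R}\ \sum_{x,i}
 \kappa(x,i)\bigl(u_i+\nabla_i\phi(x)\bigr)^2 ,
\]
where $\nabla_i\phi(x)=\phi(x+e_i)-\phi(x)$. As $n$ grows, $\ba_n$ approaches
a deterministic scalar $\ahom$, the \dfn{homogenized conductance}. Its typical
fluctuations are described by the following theorem.

\begin{theorem}[Gloria, Neukamm and Otto \cite{GNO}, Gloria and Nolen \cite{GN}]
\label{clt}
Let $d\geq2$, let $u$ be a unit vector, and suppose that the conductances are
not deterministic. There is a $\sigma>0$ such that
$\E\,u\cdot\ba_nu\to\ahom$,
$n^d\operatorname{Var}(u\cdot\ba_nu)\to\sigma^2$, and
$n^{d/2}(u\cdot\ba_nu-\ahom)$ converges in law to a centered Gaussian of
variance $\sigma^2$.
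\end{theorem}

For earlier normal approximations, see \cite{BSW,Nolen,Rossignol}. For
concentration estimates in homogenization, see \cite{AKM,GO}. Fischer
\cite{Fischer} carried the comparison with a Gaussian into the tails, up to a
number of standard deviations which is a small power of $n$.

So far, then, $\ba_n$ behaves like an average of $n^d$ independent bounded
variables. For a true average, Cram\'er's theory goes much further. The $k$th
cumulant of the sum is at most $C^kk!\,n^d$, and the probability of a small
fixed deviation decays at an exponential rate which is analytic in the
deviation. Is the same true of $\ba_n$? When $d=1$, the effective conductance
is the harmonic mean, and its rate function comes from Cram\'er's theorem
applied to the resistances; compare \cite{BGL}. When $d\geq2$ there is no such
formula, and as far as we know the question has been open, even for nearly
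constant conductances. We answer it affirmatively at every contrast.

\section{The complex analytic context}

We will obtain both properties from the absence of zeros of a Laplace
transform. Given a complex symmetric $d$ by $d$ matrix $Z$ and a bounded Borel
function $g:[\kappa_-,\kappa_+]\to\mathbb C$, we define the
\dfn{partition function} to be
\[
 \cZ_n(Z,g)=\E\exp\Bigl(n^d\tr(Z\ba_n)+\sum_{x,i}g(\kappa(x,i))\Bigr).
\]
The function $g$ allows one to vary the law of the conductances as well.

\begin{theorem}[Analyticity theorem for the effective conductance]\label{main}
Let $d\geq2$. There is an $r>0$, depending only on $d$ and the law of the
conductances, such that
\[
 \cZ_n(Z,g)\neq0\qquad\text{for all $n$, whenever }\ \|Z\|+\|g\|_\infty<r .
\]
The functions $n^{-d}\log\cZ_n$, normalized to vanish at the origin, converge
at every point of this ball and are uniformly bounded on smaller balls. In
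particular, their limit is holomorphic.
\end{theorem}

\begin{corollary}\label{cor}
Under the hypotheses of Theorem \ref{clt}, put $Y_n=u\cdot\ba_nu$.
\begin{enumerate}
\item There is a constant $C$ such that the cumulants of $n^dY_n$ satisfy
\[
 |\operatorname{cum}_k(n^dY_n)|\leq C^kk!\,n^d\qquad\text{for all }k,n\geq1 .
\]
For each $k$, the sequence $n^{-d}\operatorname{cum}_k(n^dY_n)$ converges.
\item There are a $t_0>0$ and a real analytic function $I$ on $(-t_0,t_0)$,
with $I(t)=t^2/2\sigma^2+O(t^3)$, such that for $0<t<t_0$,
\[
 \lim_{n\to\infty}n^{-d}\log\mathbb P\bigl(\pm(Y_n-\ahom)\geq t\bigr)=-I(\pm t).
\]
\end{enumerate}
\end{corollary}

\begin{proof}
The functions $\Lambda_n(z)=n^{-d}\log\cZ_n(zuu^T,0)$ are holomorphic and
uniformly bounded on a fixed disc, where they converge to some $\Lambda$.
Cauchy's formula gives (1). By Theorem \ref{clt}, $\Lambda'(0)=\ahom$ and
$\Lambda''(0)=\sigma^2>0$. For small $t$, the equation $\Lambda'(z)=\ahom+t$
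therefore has a solution $z(t)$ analytic in $t$. Put
$I(t)=z(t)(\ahom+t)-\Lambda(z(t))$. Markov's inequality gives the upper bound
in (2). Under the law tilted by $e^{zn^dY_n}$, the variable $Y_n$ has mean
$\Lambda_n'(z)$ and variance $O(n^{-d})$. Taking $z=z(\pm t')$ and letting $t'$
decrease to $t$ gives the lower bound.
\end{proof}

We note that the factorial in (1) is optimal. For fixed $n$, the Laplace
transform of a bounded nonconstant variable has a zero by Hadamard's theorem,
so $\limsup_k(|\operatorname{cum}_k|/k!)^{1/k}>0$. We also note that our
results are local. We do not compute $r$, and we assert nothing about
deviations larger than $t_0$.

Before giving the proof, we describe what replaces the harmonic mean. Rescale
the conductances so that $\ahom=1$, and enlarge the interval so that
$\kappa_-<1<\kappa_+$. Let $\ip{\cdot}{\cdot}$ be the \emph{bilinear} pairing
of vector fields on $\T$, let $P$ be the orthogonal projection onto gradients,
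and let $V$ be multiplication by $\kappa-1$. For symmetric operators $T$ and
$\Gamma$, write
\[
 T/\Gamma=T(1+\Gamma T)^{-1},\qquad\text{so that}\qquad
 (T/\Gamma)/\Gamma'=T/(\Gamma+\Gamma').
\]
This is a Schur complement: if $\Gamma=AA^T$, then $\ip{\eta}{(T/\Gamma)\eta}$
is the critical value of $\ip{\eta+A\xi}{T(\eta+A\xi)}+\ip\xi\xi$. The
minimizing field $u+\nabla\phi$ is $(1+PV)^{-1}u$, and hence
\begin{equation}\label{schur}
 n^d\,u\cdot\ba_nu=\ip uu+\ip{u}{(V/P)u}.
\end{equation}
The kernel of $P$ decays like $|x|^{-d}$, which is not summable, and $V$ is not
small. These are the two obstacles to a direct cluster expansion. We deal with
the first by introducing $P$ one length scale at a time. We deal with the
second by starting at a scale where qualitative homogenization has already
taken place.

The ingredients have a long history. The continuation of \eqref{schur} to
complex conductances is the basis of the method of Bergman and Milton; see
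\cite{GP}. Analyticity of the deterministic limit under Bernoulli
perturbations of the medium was proved by Duerinckx and Gloria \cite{DG}. Our
induction on scales follows the renormalization group for gradient fields of
Brydges and Yau \cite{BY}. It uses finite range decompositions \cite{BGM},
built from polynomials in the Laplacian as in Bauerschmidt \cite{Bau}, and
weights which evolve with the Gaussian integration, as in Adams, Buchholz,
Koteck\'y and M\"uller \cite{ABKM}. Cancelling random determinants with
anticommuting variables is the supersymmetric method \cite{Efetov}; see
\cite{BS} for its use in rigorous renormalization. The proof of Theorem
\ref{main} quotes two results, the existence of correctors and the convergence
of the cluster expansion, and we state each where it is needed.

\section{The proof of the main result}

Below, $C$ and $c$ are positive constants depending only on $d$ and
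$\kappa_\pm$. We will choose large powers of two $L$, $M$ and $\ell_1$, in that
order. Put
\[
 L_k=2^kL,\quad \delta_k=L_k^{-1/10}\quad(k\geq0),\qquad
 \ell_0=1,\quad \ell_2=M\ell_1,\quad \ell_{k+1}=L_k\ell_k\quad(k\geq2).
\]
Distances on $\T$ are measured in the maximum norm, and the edge $(x,i)$ is
regarded as sitting at $x$.

Suppose $2\leq k$ and $\ell_k\leq n$. Cut each coordinate circle at
$0,\ell_k,\dots,(\lfloor n/\ell_k\rfloor-1)\ell_k$. The resulting boxes are the
\dfn{$k$-blocks}. Their sides lie in $[\ell_k,2\ell_k)$, and each $(k+1)$-block
is a union of $k$-blocks. Two blocks \dfn{touch} if their distance is at most
one; otherwise their distance exceeds $\ell_k$. We identify a set $X$ of blocks
with its union. We write $|X|$ for the number of its blocks, $c(X)$ for the
number of its connected components, and $X^*$ for the set of blocks touching
it. At most $C^s$ connected sets of $s$ blocks contain a given block.

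\subsection{Decomposing the projection}

For $p\in(-\pi,\pi]^d$ and $j\geq0$, put
\[
 \omega_j(p)=(2^j|p|)^2(1+2^j|p|)^{-6d-2}.
\]
A set $I$ of indices, used as a subscript, denotes summation over $I$. We say
$I$ \dfn{lies above $\ell$} if $2^j\geq\ell$ for all $j\in I$. In that case,
\begin{equation}\label{omega}
 \omega_I(p)\leq C(1+\ell|p|)^{-6d}.
\end{equation}

We claim that $P=\sum_j\pi_j$, where $\pi_j$ is a convolution operator of range
at most $2^j$ with symbol $\gamma_j\hat P$, and
$0\leq\gamma_j\leq C\omega_j$, $\sum_j\gamma_j\leq1$. Indeed, write the symbol
of $-\Delta$ as $4d\sin^2t$ with $0\leq t\leq\pi/2$, and put
\[
 v_j=\Bigl(\frac{\sin 2^jt}{2^j\sin t}\Bigr)^{8d}.
\]
Then $v_0=1$, $v_{j+1}=v_j\cos^{8d}(2^jt)$, and $v_j\to0$ locally uniformly for
$p\neq0$. The difference $v_j-v_{j+1}$ lies between $0$ and $C\omega_j$. It is a
polynomial in $\sin^2t$ of degree at most $C2^j$ with no constant term, so
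$(v_j-v_{j+1})\hat P$ has range at most $C2^j$. Shifting the index by a
constant proves the claim. We put $I_k=\{j:\ell_k\leq2^j<\ell_{k+1}\}$.

\subsection{Gaussian integration}

A \dfn{field} is a pair $\Phi=(\eta,\theta)$. Here
$\eta=(\eta^1,\dots,\eta^{2d})$ consists of complex vector fields on $\T$, and
$\theta=(\theta^1,\bar\theta^1,\dots,\theta^d,\bar\theta^d)$ consists of vector
fields whose entries are operators on some finite dimensional Hilbert space. We
require these operators to anticommute and to have square zero. The bar is only
a label. A \dfn{function} is an even polynomial in the anticommuting variables
whose coefficients are entire in $\eta$. The values of functions at a field are
commuting operators, and bounds on $\|F\|$ are understood to hold at every
field. Put
\[
 N_{k,X}(\Phi)=\sum_{x\in X}\ \sum_{|\alpha|\leq2d}
 \ell_k^{2|\alpha|}|\nabla^\alpha\Phi(x)|^2,\qquad N_k=N_{k,\T},
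\]
where $|\cdot|^2$ is the sum of the squared moduli, or squared operator norms,
of the entries.

A \dfn{covariance} is a pair $G=(G^b,G^f)$ of translation invariant complex
matrices, with $G^b$ symmetric and indexed by the entries of $\eta$, and $G^f$
antisymmetric and indexed by the entries of $\theta$. For a polynomial $F$, let
$\GE_GF(\Phi)$ be the average of $F(\Phi+\Psi)$, where the moments of $\Psi$
are given by Wick's rule with two point function $G$. We regard $\pi_j$ as the
covariance which acts as $\pi_j$ on each $\eta^a$ and as
$\bigl(\begin{smallmatrix}0&\pi_j\\-\pi_j&0\end{smallmatrix}\bigr)$ on each pair
$(\theta^a,\bar\theta^a)$.

To go beyond polynomials, call $A\xi$ a \dfn{noise} for $G$ if $\xi$ is a real
standard Gaussian vector and $A$ is a complex matrix with $AA^T=G^b$. Suppose
that the coefficients of $F$ are $O(e^{B(\eta)/2})$, where $B$ is a nonnegative
quadratic form in $(\re\eta,\im\eta)$. The noise is \dfn{subcritical} for $B$
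if $B(A\xi)<|\xi|^2$ for $\xi\neq0$. We then define $\GE_GF$ by averaging
$F(\eta+A\xi,\theta)$ over $\xi$ and using Wick's rule in $\theta$.

Replacing $A$ by $sA$ gives an even holomorphic function of $s$ near $[-1,1]$.
So $t\mapsto\GE_{tG}F$ is analytic on $[0,1]$, and Wick's rule gives its Taylor
series at zero. It follows that $\GE_GF$ does not depend on the subcritical
noise chosen, and that identities between such Taylor series persist at $t=1$.
We use the following standard identities, always with subcritical noises.
\begin{enumerate}
\item[(G1)] $\GE_{G+G'}=\GE_{G'}\GE_G$.
\item[(G2)] If $F$ depends only on the field in $X$, then so does $\GE_GF$, and
only $G|_{X\times X}$ matters. If $F'$ depends only on the field in $X'$ and $G$
vanishes on $X\times X'$, then $\GE_G(FF')=\GE_GF\,\GE_GF'$.
\item[(G3)] Let
$J=c_0+\ip y\eta-\frac12\ip\eta{q^b\eta}-\frac12\ip\theta{q^f\theta}$, where
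$q=(q^b,q^f)$ has the symmetries of a covariance, $G^by=0$ and $\|qG\|<1$. Then
\[
 \GE_G(e^JF)(0)=e^{c_0}\,\frac{\det(1+q^fG^f)^{1/2}}{\det(1+q^bG^b)^{1/2}}\,
 \GE_{G(1+qG)^{-1}}F(0).
\]
\end{enumerate}
For the continuation in (G3) it suffices that $G(1+tqG)^{-1}$ have subcritical
noises depending analytically on $t\in[0,1]$.

We now specify the noises. We say $G$ is \dfn{$I$-admissible} if $G=\pi_I+E$
with $\|\hat E(p)\|\leq\tau\omega_I(p)$, where $\tau>0$ is a small constant
fixed below. Let $a$ be the Fourier multiplier $(\tau\omega_I)^{1/2}$, and use
the noise
\begin{equation}\label{noise}
 A\xi=\pi_I^{1/2}\xi'+a\zeta+\tfrac12E^ba^{-1}\bar\zeta,
\end{equation}
where $\xi'$ is a real and $\zeta$ an independent complex standard Gaussian
vector. All three multipliers are zero at $p=0$. When $E=0$ we may omit the last
two terms. Consider the Euclidean norm
\[
 |\eta|_*^2=(1-\kappa_-)|\re\eta|^2+\kappa_+|\im\eta|^2 .
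\]
With adjoints taken in this norm, the real linear map $A$ satisfies
$AA^*\leq(1-\kappa_-)\gamma_I+C\tau\omega_I$. Fix $\tau$ so small that
$1-\kappa_-+C\tau\sum_j\omega_j\leq\beta$ for some $\beta<1$. For noises $A_i$
with disjoint index sets, we get
\begin{equation}\label{sum}
 \Bigl|\sum A_i\xi_i\Bigr|_*^2\leq\beta\sum|\xi_i|^2,\qquad
 N_k\Bigl(\sum A_i\xi_i\Bigr)\leq C\sum|\xi_i|^2 .
\end{equation}
The second inequality requires the index sets to lie above $\ell_k$, and follows
from \eqref{omega}.

\subsection{The weights}

At step $k$ we will integrate out an $I_k$-admissible covariance $\Gamma_k$,
with noise $A_k$. For $k=0,1$ we take $\Gamma_k=\pi_{I_k}$ and
$A_k=\Gamma_k^{1/2}$. The others are chosen during the induction. Define
\[
 B_0(\eta)=|\eta|_*^2,\qquad
 B_k^+(\eta)=\sup_\xi\bigl\{B_k(\eta+A_k\xi)-|\xi|^2\bigr\},\qquad
 B_{k+1}=B_k^++\delta_kN_{k+1}.
\]

\begin{lemma}\label{weights}
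There are constants $C_0$ and $\beta'<1$ such that, for all large $L$ and all
admissible choices of the $\Gamma_k$, the quadratic forms above satisfy
$0\leq B_k\leq B_k^+\leq C_0N_k$. Moreover, $B_k(A\xi)\leq\beta'|\xi|^2$
whenever $A\xi$ is a sum of independent noises \eqref{noise} whose index sets
are disjoint and lie above $\ell_k$.
\end{lemma}

\begin{proof}
Unwinding the definition, $B_k(\eta)$ is the supremum over
$\xi_0,\dots,\xi_{k-1}$ of
\[
 \Bigl|\eta+\sum_{i<k}A_i\xi_i\Bigr|_*^2
 +\sum_{i<k}\delta_iN_{i+1}\Bigl(\eta+\sum_{i<l<k}A_l\xi_l\Bigr)
 -\sum_{i<k}|\xi_i|^2 .
\]
Put $\beta'=(1+\beta)/2$, and note that $\sum\delta_i\to0$ as $L\to\infty$. If
$\eta=A\xi$, then \eqref{sum} bounds the first two terms by
$\beta'(|\xi|^2+\sum|\xi_i|^2)$, which proves the last assertion. For general
$\eta$, replace $\eta$ by $\eta+A_k\xi_k$. By \eqref{sum} and Young's
inequality, the first two terms are then at most
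$C_0N_k(\eta)+\beta'\sum_{i\leq k}|\xi_i|^2$. Hence $B_k^+\leq C_0N_k$.
\end{proof}

Put $\alpha_2=2C_0$ and $\alpha_{k+1}=\alpha_k+\delta_k$. For $k\geq2$, define
the \dfn{weight}
\[
 W_k(\Phi)=\exp\bigl(\tfrac12B_k(\eta)+\tfrac12\alpha_kN_k(\theta)\bigr),
\]
and define $W_k^+$ in the same way with $B_k^+$ in place of $B_k$. Then
\begin{equation}\label{margin}
 W_k^+\exp\bigl(\tfrac12\delta_kN_{k+1}\bigr)\leq W_{k+1}.
\end{equation}

\begin{lemma}\label{integrate}
Let $k\geq2$. Suppose $F$ depends only on the field in a set $X$ of $k$-blocks,
and $\|F\|\leq W_k$. Then
\[
 \|\GE_{\Gamma_k}F\|\leq C^{|X|}\min\bigl(W_k^+,\ \exp(CN_{k,X^*})\bigr).
\]
Also, $|\GE_GF(0)|\leq C^{|X|}$ if $G$ is admissible for an index set lying
above $\ell_k$.
\end{lemma}

\begin{proof}
Let $G$ be $I$-admissible, with $I$ above $\ell_k$ and with noise $A$. Take a
cutoff $\chi$ which equals one on $X$, vanishes at distance $\ell_k/2$ from $X$,
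and satisfies $|\nabla^\alpha\chi|\leq C\ell_k^{-|\alpha|}$ for
$|\alpha|\leq 2d$. Then $N_k(\chi\Phi)\leq CN_{k,X^*}(\Phi)$. By \eqref{omega},
\begin{equation}\label{trace}
 n^{-d}\sum_p(1+\ell_k|p|)^{4d}\omega_I(p)\leq C\ell_k^{-d}.
\end{equation}

Let $B^X(\eta)$ be the minimum of $B_k$ over all $\eta'$ agreeing with $\eta$ on
$X$. In the bound on $F$ we may replace $B_k$ by $B^X$, and
$B^X\leq\min(B_k,CN_{k,X^*})$. The quadratic form $Q(\xi)=B^X(A\xi)$ has norm at
most $\beta'$ by Lemma \ref{weights}, and trace at most $C|X|$ by
\eqref{trace}. Thus $\det(1-Q)^{-1/2}\leq C^{|X|}$, and completing the square
gives
\[
 \E\,e^{B^X(\eta+A\xi)/2}\leq
 C^{|X|}\exp\bigl(\tfrac12\sup\nolimits_\xi\{B_k(\eta+A\xi)-|\xi|^2\}\bigr).
\]

For the anticommuting variables, write $G^f_{ab}=\ip{v_a}{v'_b}$, where the
$v_a$ are the rows of $\omega_I^{1/2}$ and the $v'_b$ are the columns of
$\omega_I^{-1/2}G^f$. On the exterior algebra, let $\psi_a$ be contraction with
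$v_a$ plus exterior multiplication by $v'_a$. These operators anticommute, since
$G^f$ is antisymmetric, and their vacuum expectations obey Wick's rule for
$G^f$. By \eqref{trace}, $N_k(\chi\psi)\leq C|X|$. Let $\mathsf p$ be the parity
operator. We can carry out the integration by evaluating $F$ at
$\theta'=\theta\otimes\mathsf p+1\otimes\chi\psi$ and compressing to the vacuum.
An operator $x$ of square zero satisfies $\|x\|^2=\|xx^*+x^*x\|$. When $x$ is an
entry of $\nabla^\alpha\theta'$, the cross terms in $xx^*+x^*x$ cancel. Hence
$N_k(\theta')\leq N_k(\theta)+C|X|$.

This proves the bound by $W_k^+$ and the bound at zero. The remaining bound
follows by evaluating at $\chi\Phi$ in place of $\Phi$.
\end{proof}

A \dfn{family at scale $k$} assigns to each set $S$ of $k$-blocks a function
$\rho(S)$ depending only on the field in $S$. We require that
$\rho(\emptyset)=1$, that $\rho(S\cup S')=\rho(S)\rho(S')$ when $S$ and $S'$ do
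not touch, and that $\rho(\T)$ be invariant under all translations of $\T$. Its
\dfn{activities} are
\[
 K(X)=\sum_{S\subseteq X}(-1)^{|X\setminus S|}\rho(S).
\]
They factor over connected components, and $\rho(S)=\sum_{X\subseteq S}K(X)$.
Put $m_0=d+2^{d+1}$ and $m=2m_0+1$. We say the family is \dfn{small} if
\begin{equation}\label{small}
 \|K(X)\|\leq L_k^{-m\,c(X)-|X|}\,W_k\qquad\text{for all }X.
\end{equation}
Note that only one weight appears, however many components $X$ has.

\subsection{The first scale}

We need the following standard property of Schur complements.

\begin{lemma}\label{complex}
Let $k\in\{0,1\}$, and let $T$ be complex symmetric with
$-\re\ip\eta{T\eta}\leq B_k(\eta)$ for all $\eta$. Then $T/\Gamma_k$ exists, and
$-\re\ip\eta{(T/\Gamma_k)\eta}\leq B_k^+(\eta)$.
\end{lemma}

\begin{proof}
Put $Q(\xi)=\ip{\eta+A_k\xi}{T(\eta+A_k\xi)}+\ip\xi\xi$. By Lemma \ref{weights},
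its quadratic part $Q_2$ has positive definite real part on real vectors. So
$Q$ has a unique complex critical point $\xi_0$, and
$Q(\re\xi_0)=Q(\xi_0)-Q_2(\im\xi_0)$. Therefore
$-\re Q(\xi_0)\leq-\re Q(\re\xi_0)\leq B_k^+(\eta)$.
\end{proof}

For a set of sites $S$, put $V_S=1_SV$ and $T_S=V_S/\Gamma_0$. Lemma
\ref{complex} applies to $V_S$, by our choice of $B_0$. Explicitly,
\begin{equation}\label{resolvent}
 T_S=V_S-V_SA_0(1+A_0V_SA_0)^{-1}A_0V_S,\qquad
 \kappa_-\leq1+A_0V_SA_0\leq\kappa_+ .
\end{equation}
In particular, $T_S$ is supported on $S\times S$ and $\|T_S\|\leq C$. The same
definition makes sense on $\Z^d$. The next lemma is the only place where we use
that the number subtracted from $\kappa$ is $\ahom$.

\begin{lemma}\label{homog}
Fix $M$. Let $S\subset\Z^d$ be a disjoint union of at most $2^{d+2}$ boxes with
sides in $[\ell_2,2\ell_2)$. As $\ell_1\to\infty$,
\[
 \sup\bigl\{|\ip\eta{T_S\eta}|:N_{1,S}(\eta)\leq1\bigr\}\longrightarrow0
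\]
in probability, uniformly in $S$.
\end{lemma}

\begin{proof}
Cut $S$ into boxes $Q$ with sides comparable to $\epsilon\ell_1$. By the
Poincar\'e inequality, replacing $\eta$ by its average on each $Q$ changes
$\ip\eta{T_S\eta}$ by at most $C\epsilon$. For fixed $\epsilon$ the number of
boxes is bounded. So it suffices to show that
$\ell_1^{-d}\ip{1_{Q'}e_{i'}}{T_S1_Qe_i}\to0$ in mean square.

We recall the existence of correctors; see e.g.\ \cite{Biskup}. Since
$\ahom=1$, there is a stationary, square integrable, mean zero gradient field
$\varphi$ on $\Z^d$ such that $\jmath=\kappa(e_i+\varphi)-e_i$ has mean zero
and divergence zero. Put $y=1_Q(e_i+\varphi)$. Then
$V_Sy=1_Q(\jmath-\varphi)$ and $(1+\Gamma_0V_S)y=1_Qe_i+R$, where
\[
 R=(1-\Gamma_0)(1_Q\varphi)+\Gamma_0(1_Q\jmath).
\]
Thus $T_S1_Qe_i=1_Q(\jmath-\varphi)-T_SR$. The first term makes a negligible
contribution by the mean ergodic theorem. It remains to see that
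$\E|R|^2=o(\ell_1^d)$.

If $f$ is a stationary field with matrix spectral measure $\mu_f$, and $H$ is a
Fourier multiplier, then
\[
 \frac{\E|H(1_Qf)|^2}{\operatorname{vol}Q}
 =\iint\tr\bigl(\hat H(p+p')\mu_f(dp)\hat H(p+p')^*\bigr)\,\nu_Q(dp'),
\]
where $\nu_Q$ is the Fej\'er probability measure of $Q$, which concentrates at
zero. By ergodicity, $\mu_\varphi$ and $\mu_\jmath$ have no atom at zero. Away
from zero we have $(1-\hat P)\mu_\varphi=0$ and $\hat P\mu_\jmath=0$, while
$\hat\Gamma_0\to\hat P$ boundedly and locally uniformly. Dominated convergence
finishes the proof.
\end{proof}

\begin{proposition}\label{first}
Put $G_2=P-\Gamma_0-\Gamma_1$. Given any large $L$, we can choose $M$, $\ell_1$,
$n_0$ and $r$ so that the following holds. For $n\geq n_0$ and
$\|Z\|+\|g\|_\infty<r$, there is a small family $\rho_2$ at scale $2$ with
\[
 \cZ_n(Z,g)=e^{n^d\tr Z}\,\GE_{G_2}\rho_2(\T)(0).
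\]
\end{proposition}

\begin{proof}
By Takagi's factorization, $Z=-\frac12\sum_{a\leq d}h^a(h^a)^T$ with
$|h^a|^2\leq2\|Z\|$. Put $h^a=0$ for $a>d$, and regard $h$ as a constant field.
For a symmetric operator $T$, put
\[
 F_T(\Phi)=\exp\Bigl(-\frac12\sum_{a=1}^{2d}\ip{\eta^a+h^a}{T(\eta^a+h^a)}
 -\sum_{a=1}^d\ip{\bar\theta^a}{T\theta^a}\Bigr).
\]
Let $g_b$ be the sum of $g(\kappa(x,i))$ over the edges of the $2$-block $b$, and
define
\[
 \rho_2(S)=\E\Bigl[F_{T_S/\Gamma_1}\prod_{b\in S}e^{g_b}\Bigr].
\]
Since $\Gamma_0+\Gamma_1$ has range at most $\ell_2/2$, both $T_S$ and
$T_S/\Gamma_1$ are additive over sets which do not touch. By independence,
$\rho_2$ is a family. When we apply $\GE_{G_2}$ to $F_T$, the commuting
variables produce $\det(1+G_2T)^{-d}$ and the anticommuting ones produce
$\det(1+G_2T)^d$. So $\GE_{G_2}F_T(0)=F_{T/G_2}(0)$, and \eqref{schur} gives the
asserted identity. It remains to prove that $\rho_2$ is small.

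Put $T^Y=\sum_{S\subseteq Y}(-1)^{|Y\setminus S|}T_S$. This operator is
supported on $Y\times Y$ and vanishes unless $Y$ is connected. We claim that
\begin{equation}\label{tail}
 \|T^Y\|\leq C2^{|Y|}e^{-cM|Y|}\qquad\text{if }|Y|>2^{d+2}.
\end{equation}
Approximate the inverse in \eqref{resolvent}, with error $Ce^{-c\nu}$, by a
polynomial of degree $\nu=\lfloor2^{-d-2}M|Y|\rfloor$ which does not depend on
$S$. The result is a combination of products $V_S\Gamma_0V_S\cdots\Gamma_0V_S$
with at most $\nu+2$ factors $V_S$. These are sums over paths in $S$ with steps
of length at most $\ell_1/2$. Such a path meets at most
$2^d\lceil(\nu+2)/M\rceil<|Y|$ blocks, so it cancels in the alternating sum.
This proves \eqref{tail}.

Let $\varepsilon>0$. Call a block $b$ \dfn{good} if
$|\ip\eta{T^Y\eta}|\leq\varepsilon N_{1,Y}(\eta)$ for all $\eta$ and all
connected $Y\ni b$ with $|Y|\leq2^{d+2}$, and \dfn{bad} otherwise. If $n_0$ is a
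large multiple of $\ell_2$, these sets can be regarded as subsets of $\Z^d$. By
Lemma \ref{homog}, a block is then bad with probability at most $\varepsilon$
once $\ell_1$ is large. This event depends only on a bounded number of nearby
blocks, so any $s$ given blocks are all bad with probability at most
$\varepsilon^{cs}$.

Now fix $X$ and the conductances, and put $\varrho=4eL_2^{m+1}$. Attach a
parameter $s_b$ to each $b\in X$. For good blocks it ranges over the complex disc
$|s_b|\leq\varrho$, and for bad blocks it ranges over $\{0,1\}$. Put
\[
 T(s)=\sum_{Y\subseteq X}T^Y\prod_{b\in Y}s_b,\qquad
 F(s)=F_{T(s)/\Gamma_1}\prod_{b\in X}e^{s_bg_b}.
\]
Then $T(1_S)=T_S$ for $S\subseteq X$. In general $T(s)=T_S+T'$, where $S$ is the
set of bad blocks with $s_b=1$, and $T'$ is the sum over those $Y$ which contain
a good block. By \eqref{tail} and the definition of good blocks,
\[
 |\ip\eta{T'\eta}|\leq\Bigl(C\varepsilon\varrho^{2^{d+2}}
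 +\sum_{l\geq1}(C\varrho e^{-cM})^l\Bigr)N_1(\eta)\leq\delta_0N_1(\eta),
\]
provided $M$ is large and $\varepsilon$ is small. So
$-\re\ip\eta{T(s)\eta}\leq B_1(\eta)$. By Lemma \ref{complex},
$\tilde T=T(s)/\Gamma_1$ is holomorphic in the good parameters and satisfies
\[
 -\re\ip\eta{\tilde T\eta}\leq B_1^+(\eta)\leq C_0N_1(\eta).
\]

Rotating the phase of $\eta$ and polarizing, we find that $\tilde T=D^TT''D$,
where $D=(\ell_1^{|\alpha|}\nabla^\alpha)_{|\alpha|\leq2d}$ and
$\|T''\|\leq2C_0$. Viewing $D\bar\theta^a$ as a row and $D\theta^a$ as a column
of operators, we get
$\|\sum_a\ip{\bar\theta^a}{\tilde T\theta^a}\|\leq C_0N_1(\theta)$. Since
$\tilde T$ is supported on $X\times X$, we may replace $h$ by $\chi h$, with
$\chi$ as in Lemma \ref{integrate}. Moreover,
\[
 B_1^+(\eta+\chi h)\leq B_2(\eta)+C\delta_1^{-1}\ell_2^d\|Z\|\,|X| .
\]
Hence $\|F(s)\|\leq e^{|X|}W_2$ if $r$ is small enough.

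The activity $K(X)$ is the expectation of the iterated difference of $F(s)$
between $s_b=1$ and $s_b=0$. Each bad block costs a factor $2$. By the Schwarz
lemma, each good block costs $2/\varrho$. Summing over the possible sets of bad
blocks,
\[
 \|K(X)\|\leq\bigl(2e(\varrho^{-1}+\varepsilon^c)\bigr)^{|X|}W_2
 \leq L_2^{-(m+1)|X|}W_2
\]
as soon as $\varepsilon^c\leq\varrho^{-1}$. This implies \eqref{small}. The order
of our choices was $L$, then $M$ and $\varepsilon$, then $\ell_1$, and finally
$n_0$ and $r$.
\end{proof}

\subsection{The inductive step}

Write $\Tay F$ for the Taylor polynomial of $F$ of degree two at $\Phi=0$. We
integrate out one scale and remove the Taylor polynomial of the logarithm. What
is left is of third order, and this makes it contract.

\begin{proposition}\label{step}
The following holds when $L$ is larger than a constant. Let $k\geq2$ and
$\ell_{k+1}\leq n$. Let $\rho$ be a small family at scale $k$, and let
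$\Gamma_k$ be $I_k$-admissible, with range at most $\ell_{k+1}/2$. Then there is
a small family $\rho'$ at scale $k+1$ such that
\[
 \GE_{\Gamma_k}\rho(\T)=e^J\rho'(\T),\qquad
 J=c_k+\ip y\eta-\tfrac12\ip\eta{q^b\eta}-\tfrac12\ip\theta{q^f\theta}.
\]
Here $|c_k|\leq Cn^d/L_k$, the field $y$ is constant, and $q=\sum_{s\geq1}q_s$,
where $q_s$ is translation invariant, has range at most $2s\ell_{k+1}$, and
satisfies
\begin{equation}\label{qbound}
 \|\hat q_s(p)\|\leq CL_k^{-1}2^{-s}(1+\ell_{k+1}|p|)^{4d}.
\end{equation}
\end{proposition}

\begin{proof}
In this proof we write $L$ for $L_k$, and put $\epsilon=L^{-m_0-1}$. Thus
$\epsilon=L^{m_0-m}$ and $\epsilon^2=L^{-m-1}$. The letter $X$ denotes sets of
$k$-blocks, and $U,Y$ denote sets of $(k+1)$-blocks. Let $\overline X$ be the
set of $(k+1)$-blocks meeting $X$, and abbreviate $N_{k+1,U^*}$ to $N_U$.

\emph{Integration.} Put $f_X=\GE_{\Gamma_k}K(X)$. By Lemma \ref{integrate},
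\begin{equation}\label{fX}
 \|f_X\|\leq w(X)\min\bigl(W_k^+,\exp(CN_{k,X^*})\bigr),\qquad
 w(X)=C^{|X|}L^{-m\,c(X)-|X|}.
\end{equation}
By (G2), $\tilde\rho(S)=\GE_{\Gamma_k}\rho(S)$ is a family at scale $k+1$. Its
activities are $\tilde K(U)=\sum_{\overline X=U}f_X$. Call $X$ \dfn{short} if it
is connected and $|X|\leq2m$. We claim that for connected $U$,
\begin{equation}\label{reblock}
 \sum_{\overline X=U}w(X)\leq\epsilon L^{-2|U|},\qquad
 \sum_{\substack{\overline X=U\\X\text{ not short}}}w(X)\leq2\epsilon^2L^{-2|U|}.
\end{equation}
A component $X_i$ of $X$ is covered by a walk through at most $2|X_i|$ blocks,
and any $L/2$ consecutive blocks of this walk meet at most $2^d$ of the
$(k+1)$-blocks. So $|U|\leq\sum_i(2^d+|X_i|/4)$. There are at most $(2L)^d|U|$
of the $k$-blocks in $U$, and for any one of them, $b$,
\[
 (2L)^d\sum_{X_i\ni b\text{ connected}}w(X_i)\,(eL^2)^{2^d+|X_i|/4}
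 \leq C\epsilon\sum_{l\geq1}(CL^{-1/2})^l\leq\epsilon .
\]
The terms with $l>2m$ contribute at most $\epsilon^2$. Thus the sets $X$ with $t$
components contribute at most $(eL^2)^{-|U|}(\epsilon|U|)^t/t!$ to the first sum
in \eqref{reblock}, and the connected ones which are not short contribute at most
$(eL^2)^{-|U|}\epsilon^2|U|$. Summing over $t$ proves the claim.

\emph{Extraction.} We recall the cluster expansion \cite{KP}. There is a constant
$c_1>0$ such that, whenever the activities of connected sets are bounded by
$c_1^{|Y|}$, the logarithm of $\sum_{U\subseteq S}\tilde K(U)$ is given by its
power series in these activities. Only monomials
$\tilde K(Y_1)\cdots\tilde K(Y_t)$ with $\bigcup Y_i$ connected occur. The sum of
the absolute values of the terms, with each $\tilde K(Y)$ replaced by
$c_1^{|Y|}$, is at most $C|S|$.

For connected $U$, let $\mathcal C_U$ be the sum of the terms with
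$\bigcup Y_i=U$. If $N_U(\Phi)\leq1$, then
$\|\tilde K(Y)\|\leq C\epsilon L^{-2|Y|}$ for connected $Y\subseteq U$, by
\eqref{fX} and \eqref{reblock}. At such fields the series converges in norm, and
\[
 \|\mathcal C_U\|\leq\epsilon(CL^{-2})^{|U|},\qquad
 \|\mathcal C_U-\tilde K(U)\|\leq\epsilon^2(CL^{-2})^{|U|}.
\]
Put $J_U=\Tay\mathcal C_U$. Cauchy's estimates along the line $t\mapsto t\Phi$
and \eqref{reblock} give, at all fields,
\begin{equation}\label{JU}
\begin{aligned}
 \|J_U\|&\leq\epsilon(CL^{-2})^{|U|}(1+N_U),\\
 \Bigl\|J_U-\sum_{\overline X=U,\ X\text{ short}}\Tay f_X\Bigr\|
 &\leq\epsilon^2(CL^{-2})^{|U|}(1+N_U).
\end{aligned}
\end{equation}

The sum $J=\sum_UJ_U$ is $\Tay\log\tilde\rho(\T)$. It is therefore invariant
under all translations, although the blocks are not. In particular its linear
coefficient $y$ is constant. Let $q_s$ be the translation average of the
contribution to $q$ from the sets with $|U|=s$. The corresponding quadratic
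function is bounded by $\epsilon(CL^{-2})^sN_{k+1}$, which gives \eqref{qbound}
by polarization. For $q^f$, one polarizes by taking
$\theta=v\psi_1+v'\psi_2$, with $v,v'$ complex valued and $\psi_1,\psi_2$ two
creation operators. The bound on $c_k$ also follows from \eqref{JU}. Define
\[
 \rho'(S)=\tilde\rho(S)\exp\Bigl(-\sum_{U\subseteq S}J_U\Bigr).
\]
This is a family, and $\GE_{\Gamma_k}\rho(\T)=e^J\rho'(\T)$.

\emph{Contraction.} The activities of $\rho'$ are
\begin{equation}\label{Kprime}
 K'(Y)=\sum\tilde K(U_0)\prod_{U\in\mathcal U}(e^{-J_U}-1),
\end{equation}
where the sum is over sets $U_0$ and collections $\mathcal U$ of distinct
connected sets which together have union $Y$. Put $\delta=\delta_k/(2\cdot3^d)$,
and let $Y$ be connected. We say that a term $f_XH$, with $X\subseteq Y$ possibly
empty and $\|H\|\leq\lambda e^{\delta N_Y}$, has \dfn{cost} $\lambda w(X)$. It
suffices to write $K'(Y)$ as a sum of terms of total cost at most
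$(2L)^{-m-|Y|}$. Indeed, when we multiply over the components $Y_i$ of an
arbitrary set, we have $\prod f_{X_i}=f_{\bigcup X_i}$ by (G2), so \eqref{fX}
contributes a single factor $W_k^+$. Also $\sum_iN_{Y_i}\leq3^dN_{k+1}$. So
\eqref{margin} gives \eqref{small} at scale $k+1$.

Call the components of $U_0$ and the members of $\mathcal U$ the pieces of a term
in \eqref{Kprime}. Since $1+x\leq t^{-1}e^{tx}$ for $x\geq0$ and $0<t\leq1$, the
first bound in \eqref{JU} yields
\begin{equation}\label{expJ}
\begin{aligned}
 \|e^{-J_U}-1\|&\leq\epsilon(CL^{-3/2})^{|U|}\exp(L^{-|U|/2}N_U),\\
 \|e^{-J_U}-1+J_U\|&\leq\epsilon^2(CL^{-3/2})^{|U|}\exp(L^{-|U|/2}N_U).
\end{aligned}
\end{equation}
The exponents, summed over all connected $U\subseteq Y$, are at most
$CL^{-1/2}N_Y\leq\delta N_Y$. Together with \eqref{reblock}, this shows that a
piece $U$ of either kind contributes a factor of at most
$\epsilon(CL^{-3/2})^{|U|}$ to the cost. The sizes of the pieces add up to at
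least $|Y|$. So the terms with at least two pieces have total cost at most
\[
 (2eL)^{-|Y|}\sum_{t\geq2}\frac{(\epsilon|Y|)^t}{t!}\leq\epsilon^2(2L)^{-|Y|}.
\]

The terms with one piece add up to $\tilde K(Y)+e^{-J_Y}-1$. We write this as
\[
 \sum_{X\text{ short}}(f_X-\Tay f_X)+\sum_{X\text{ not short}}f_X
 +\Bigl(\sum_{X\text{ short}}\Tay f_X-J_Y\Bigr)+(e^{-J_Y}-1+J_Y),
\]
with $\overline X=Y$ in each sum. By \eqref{reblock}, \eqref{JU} and
\eqref{expJ}, each of the last three expressions costs at most
$\epsilon^2(2L)^{-|Y|}$.

The first sum is empty unless $|Y|\leq2^d$. It has at most $CL^d$ terms, each
with $w(X)\leq CL^{-m-|Y|}$. Put $\nu^2=N_{k,X^*}(\Phi)$. By \eqref{fX} and
Cauchy's estimates,
\[
 \|f_X-\Tay f_X\|\leq Cw(X)\nu^3e^{C\nu^2}.
\]
The discrete Sobolev inequality on a $(k+1)$-block, which holds for functions
with values in any normed space, gives
$|\nabla^\alpha\Phi(x)|^2\leq C\ell_{k+1}^{-d-2|\alpha|}N_Y$ for $x\in X^*$ and
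$|\alpha|\leq d$. The terms of $\nu^2$ with $|\alpha|>d$ add up to at most
$L^{-2d}N_Y$. Hence $\nu^2\leq CL^{-d}N_Y$. Regarding the first sum as a term
with $X=\emptyset$, its cost is at most
\[
 CL^d\cdot L^{-m-|Y|}\cdot L^{-3d/2}\delta^{-3/2}\leq CL^{-m-1/2}(2L)^{-|Y|},
\]
since $d\geq2$. The total cost is thus at most $CL^{-m-1/2}(2L)^{-|Y|}$, which
is less than $(2L)^{-m-|Y|}$ for large $L$.
\end{proof}

\subsection{The absence of zeros}

Fix $L$ large, and then the parameters of Proposition \ref{first}. For the
finitely many $n<n_0$, we get $\cZ_n\neq0$ by decreasing $r$. Let $n\geq n_0$,
and let $k_*$ be the last $k$ with $\ell_k\leq n$.

We say an operator has \dfn{size $\lambda$ above $\ell$} if it is given as a sum
$\sum_{2^j\geq\ell}E_j$ of convolution operators, where $E_j$ has range at most
$2^j$ and $\|\hat E_j\|\leq\lambda\omega_j$. Suppose that $E$ and $E'$ have sizes
$\lambda$ and $\lambda'$ above $\ell_{k+1}$, and let $q$ be as in Proposition
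\ref{step}. Then
\begin{equation}\label{product}
 EqE'\text{ has size }C\lambda\lambda'/L_k\text{ above }\ell_{k+1}.
\end{equation}
Indeed, $E_iq_sE'_j$ has range at most $4s2^{\max(i,j)}$, and we assign it to the
index $\max(i,j)+\lceil\log_24s\rceil$. By \eqref{omega}, the sum over the
smaller of $i$ and $j$ absorbs the factor $(1+\ell_{k+1}|p|)^{4d}$ in
\eqref{qbound}. The shift of the index costs a factor $Cs^{6d}$, because
$\omega_j\leq2^{6dl}\omega_{j+l}$, and this is summable against $2^{-s}$.

For $2\leq k\leq k_*$ we now construct small families $\rho_k$ and covariances
\[
 G_k=\sum_{2^j\geq\ell_k}(\pi_j+E_{k,j}),
\]
where $\sum_jE_{k,j}$ has size $C\sum_{i<k}L_i^{-1}\leq\tau$. We start with
$\rho_2$ and $G_2$. Given $\rho_k$ and $G_k$ with $k<k_*$, let $\Gamma_k$ be the
part of the sum with $j\in I_k$, and let $G'=G_k-\Gamma_k$. Proposition
\ref{step} gives $\rho_{k+1}$, $c_k$, $y$ and $q$. Put
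\[
 G_{k+1}=G'(1+qG')^{-1}=G'-G'qG'+G'qG'qG'-\cdots .
\]
By \eqref{product}, $G_{k+1}-G'$ has size $C/L_k$ above $\ell_{k+1}$. After
symmetrizing or antisymmetrizing each summand, $G_{k+1}$ has the required form.

The same estimate shows that $G'(1+tqG')^{-1}$ is admissible for $0\leq t\leq1$.
Its noise \eqref{noise} is analytic in $t$, and is subcritical for $B_{k+1}$ by
Lemma \ref{weights}. Both $\rho_{k+1}(\T)$ and $\GE_{\Gamma_k}\rho_k(\T)$ are
bounded by multiples of $W_{k+1}$. Finally, $G'$ annihilates the constant field
$y$, since $\omega_j(0)=0$. So (G1) and (G3) apply. Writing $D_k$ for the ratio
of determinants in (G3), we obtain
\begin{equation}\label{final}
 \cZ_n(Z,g)=e^{n^d\tr Z}\prod_{k=2}^{k_*-1}\bigl(e^{c_k}D_k\bigr)\cdot
 \GE_{G_{k_*}}\rho_{k_*}(\T)(0).
\end{equation}
There are fewer than $L_{k_*}^d$ blocks at the last scale. By Lemma
\ref{integrate} and \eqref{small},
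\[
 \bigl|\GE_{G_{k_*}}\rho_{k_*}(\T)(0)-1\bigr|
 \leq\sum_{X\neq\emptyset}C^{|X|}L_{k_*}^{-m\,c(X)-|X|}
 \leq\exp(L_{k_*}^{d-m})-1\leq\tfrac12 .
\]
No factor in \eqref{final} vanishes, so $\cZ_n(Z,g)\neq0$.

\subsection{The infinite volume limit}

Fix $Z$ and $g$. The quantities $n^{-d}c_k$ and $n^{-d}\log|D_k|$ are bounded by
$C/L_k$, which is summable. We show that each converges as $n\to\infty$.

Call a set of $k$-blocks \dfn{interior} if it is at distance more than $2\ell_k$
from the hyperplanes $x_i=0$. It then consists of cubes of side exactly
$\ell_k$. We claim that, for each fixed $k$, the kernels $E_{k,j}$ converge as
$n\to\infty$, and that the activities of $\rho_k$ on interior sets of a given
shape are translates of one function, which converges locally uniformly. For
$k=2$ these objects are eventually independent of $n$.

Assume the claim for $k$. Then the kernel of $\Gamma_k$ converges. For interior
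$X$ of a given shape, the proof of Lemma \ref{integrate} bounds
$\GE_{s^2\Gamma_k}K(X)$ uniformly in $n$, for $s$ in a fixed complex
neighborhood of $[-1,1]$. Its Taylor coefficients in $s$ converge, so $f_X$
converges by Vitali's theorem. By (G2), $f_X$ is the same for all interior
translates of $X$. The same then holds for $J_U$ and for the activities of
$\rho_{k+1}$. Among connected sets of a given size, those which are not interior
form a vanishing fraction, and \eqref{JU} is uniform. So $n^{-d}c_k$ and each
kernel $q_s$ converge. Each $E_{k+1,j}$ is a finite sum of products of convergent
kernels, so it converges too. This proves the claim.

Next, $n^{-d}\log|D_k|$ is the real part of a uniformly convergent series in the
normalized traces $n^{-d}\tr(qG')^i$, taken separately for the two kinds of
variables. By \eqref{omega} and \eqref{qbound}, discarding the summands of $q$ and
$G'$ with large index changes these traces by an amount which is small uniformly
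in $n$. What remains is the trace of the value at the origin of a convergent
kernel. Hence $n^{-d}\log|D_k|$ converges.

By \eqref{final}, the real part of $n^{-d}\log\cZ_n$ therefore converges at every
point of the ball. It is also bounded above by $Cr$, directly from the definition
of $\cZ_n$. The Borel--Carath\'eodory inequality, applied on each complex line
through the origin, bounds $n^{-d}\log\cZ_n$ uniformly on smaller balls. On each
such line, any two subsequential limits have the same real part and vanish at the
origin, so they coincide. This proves Theorem \ref{main}. \qed

\end{document}
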